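\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sss}{\mathscr{S}}
\newcommand{\vp}{\varphi}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\title[Intermediate entropies on K\"ahler manifolds]
{Intermediate entropies for holomorphic maps of compact K\"ahler manifolds}
\author{Claude}
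\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a surjective holomorphic self-map of a compact K\"ahler manifold
has compact invariant sets and ergodic measures of every positive entropy up to
its topological entropy. No hyperbolicity, gluing property or condition on the
dynamical degrees is assumed. This establishes Katok's intermediate entropy
conjecture for these maps in every dimension, except possibly for the value zero.
In particular, minimal automorphisms and uniquely ergodic automorphisms have zero
entropy.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{system} we mean a continuous self-map $f$ of a compact metric space
$(X,d)$. We write $h(f)$ for its topological entropy and put
$$\sH(X,f):=\{h_\mu(f):\mu\text{ is an ergodic invariant probability measure}\}.$$
Katok's horseshoe theorem \cite{Ka,KH} gives $\sH(X,f)\supset[0,h(f))$ for
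$C^{1+\alpha}$ diffeomorphisms of surfaces, and he conjectured the same inclusion
for smooth diffeomorphisms in all dimensions. Positive results have mostly come
from hyperbolicity or from some way of gluing orbits. See
\cite{QS,Bur,CM,HXX,Sunapp}, and \cite{Sun}, where a dense set of intermediate
entropies and pressures is obtained from the Climenhaga--Thompson structure.

Smoothness alone is not enough. Lin and Tian \cite{LT} recently constructed
$C^\infty$ diffeomorphisms with $\sH(X,f)=\{0,h(f)\}$ and $h(f)>0$ on every closed
manifold of dimension at least three. One is thus led to ask for a natural
category of maps in which Katok's prediction holds in every dimension, with no
dynamical hypothesis. We show that, for positive values of the entropy,
holomorphic maps of K\"ahler manifolds form such a category.

\begin{theorem}\label{thmain}
Let $f$ be a surjective holomorphic self-map of a compact connected K\"ahler
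manifold $X$. For every $c\in(0,h(f)]$ there are a compact invariant set
$\Lambda$ and an ergodic measure $\mu$ supported on $\Lambda$ such that
$$h_\mu(f)=h(f|_\Lambda)=c.$$
\end{theorem}

Let $\lambda_q$ be the $q$-th dynamical degree, that is, the spectral radius of
$f^*$ on $H^{q,q}(X,\RR)$. By the theorems of Gromov \cite{Gr} and Yomdin
\cite{Yo},
\begin{equation}\label{eq_gy}
h(f)=\ln\max_q\lambda_q .
\end{equation}
If one degree is strictly larger than the others, then ergodic measures of large
entropy are hyperbolic by De Th\'elin's inequalities \cite{dT}. For such
automorphisms Theorem \ref{thmain} follows from Katok's horseshoe theorem, and
much more is known; see \cite{DS2,LZ}. The new case is that of a repeated maximal
degree. Then there may be no periodic point and no hyperbolic measure, as the
product of any map with a minimal translation of a complex torus shows.

Herman \cite{He} constructed a minimal real-analytic diffeomorphism of positive
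entropy. Cantat and Paris-Romaskevich \cite{CP} remark that no such example is
known among automorphisms of compact K\"ahler manifolds. They conjecture that
minimal automorphisms exist only on tori, and prove this for surfaces. Theorem
\ref{thmain} rules out positive entropy in all dimensions.

\begin{corollary}\label{co_min}
Let $(X,f)$ be as in Theorem \ref{thmain}. If $f$ is minimal or uniquely ergodic,
then $h(f)=0$.
\end{corollary}

The value zero is supplied by any periodic orbit. This gives the full conjecture
under a mild topological condition.

\begin{corollary}\label{co_zero}
Let $(X,f)$ be as in Theorem \ref{thmain}. If the Euler characteristic of $X$ or
$\chi(X,\mathcal O_X)$ is nonzero, then $\sH(X,f)=[0,h(f)]$. In particular, this
holds on rationally connected projective manifolds and on irreducible
hyperk\"ahler manifolds.
\end{corollary}

As in \cite{Sun}, we obtain invariant sets by selecting orbit segments and
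estimating the entropy from both sides. The gluing property is replaced by a
\emph{branching structure} (Definition \ref{def_br}): a family of discs, each of
which has almost $e^{nh(f)}$ separated pieces that $f^n$ maps to discs of the
family. We have no control on which discs are reached. However, the discs are so
few, up to exponentially small errors, that a sparse random set of orbit segments
serves all of them at once. This leads to exact values of the entropy in Section
\ref{sec_inv}. In Section \ref{sec_disc} we construct the branching structure from
holomorphic discs whose dimension is the \emph{first} index of a maximal degree.
Their volume growth is governed by cohomology, whatever happens in the other
directions.

We do not know whether $0\in\sH(X,f)$ for every map in Theorem \ref{thmain}. The
proof gives arbitrarily small entropies, but it does not reach this endpoint.

\section{Preliminaries}

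\subsection{Entropy}
It is convenient to include the final time in the Bowen metric:
$$d_n(x,y):=\max\{d(f^j(x),f^j(y)):0\le j\le n\}.$$
For $K\subset X$, let $\sss(K,n,\delta)$ be the largest cardinality of a subset of
$K$ whose points are pairwise at $d_n$-distance greater than $\delta$. Put
$$h(K,\delta):=\limsup_{n\to\infty}\frac1n\ln\sss(K,n,\delta),\qquad
h(K):=\sup_{\delta>0}h(K,\delta).$$
A set $\Lambda$ is \emph{invariant} if $f(\Lambda)\subset\Lambda$.

\begin{definition}
A \emph{constraint} is a pair $S=(N,A)$, where $N\ge1$ is an integer and
$A\subset X$ is compact. For a positive multiple $M$ of $N$, put
$$S[M]:=\bigcap_{0\le i<M/N}f^{-iN}(A),\qquad K_S:=\bigcap_MS[M],\qquad
\Lambda_S:=\bigcup_{j=0}^{N-1}f^j(K_S).$$
The set $\Lambda_S$ is compact and invariant, and we write $h(S):=h(\Lambda_S)$.
A constraint $S'=(N',A')$ \emph{refines} $S$ if $N$ divides $N'$ and
$A'\subset S[N']$.
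\end{definition}

Refinement is reflexive and transitive, and it implies
$\Lambda_{S'}\subset\Lambda_S$.

\begin{lemma}\label{le_count}
If $K_S\ne\emptyset$, then for every $\delta>0$,
$$\limsup_{M\to\infty,\ N|M}\frac1M\ln\sss(S[M],M,\delta)\le h(S).$$
\end{lemma}

\begin{proof}
Call the left side $b$. Apply the construction in the proof of the variational
principle \cite[Theorem 8.6]{Wa} to $g=f^N$, the metric $d_N$, and separated
subsets of $S[M]$ of maximal cardinality. It gives a $g$-invariant measure $\mu$
with $h_\mu(g)\ge Nb$, which is a limit of measures carried by $A$. Hence
$\mu(A)=1$, so $\mu(K_S)=1$ and $h_\mu(g)\le Nh(S)$.
\end{proof}

\subsection{Expansiveness}
Put $\Gamma_\delta(x):=\{y:d_n(x,y)\le\delta\text{ for all }n\}$ and
$h^*(\delta):=\sup_xh(\Gamma_\delta(x))$. The system is \emph{asymptotically
entropy expansive} if $h^*(\delta)\to0$ as $\delta\to0$. We use three known facts.
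\begin{enumerate}
\item Every $C^\infty$ map of a compact manifold is asymptotically entropy
expansive \cite{Buz,Yo}.
\item For an asymptotically entropy expansive system, $h(f)$ is finite and
$\mu\mapsto h_\mu(f)$ is upper semi-continuous \cite{Mi}. Hence every nonempty
compact invariant set $\Lambda$ carries an ergodic measure of entropy $h(\Lambda)$.
\item For every compact invariant set,
$h(\Lambda)\le h(\Lambda,\delta)+h^*(\delta)$ \cite[Theorem 2.4]{Bo}.
\end{enumerate}

\begin{lemma}\label{le_cover}
Let $S=(N,A)$. If $A$ is covered by $W$ sets of $d_N$-diameter at most $\delta$,
then $h(S)\le\frac1N\ln W+h^*(\delta)$.
\end{lemma}

\begin{proof}
We have $\sss(f^j(K_S),m,\delta)\le\sss(K_S,m+j,\delta)\le W^{\lceil(m+j)/N\rceil}$.
Thus $h(\Lambda_S,\delta)\le\frac1N\ln W$, and (3) applies.
\end{proof}

\subsection{The branching structure}
Suppose that $f$ is $L$-Lipschitz, where $L\ge2$. Fix a nonempty compact metric
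space $D$, numbers $\theta\in(0,1)$ and $\rho>0$, and a nonempty set $\cg$ of
continuous maps $D\to X$. We denote the uniform distance on $\cg$ by $\dist$, and
composition of maps by juxtaposition.

\begin{definition}
The set $\cg$ is \emph{thin} if, for every $\sigma>0$ and all large $t$, it is
covered by at most $\exp(e^{\sigma t})$ balls of radius $e^{-t}$ centered in $\cg$.
\end{definition}

A thin set is totally bounded, hence uniformly equicontinuous.

\begin{definition}
Let $S=(N,A)$. A finite set $\Psi$ of $\theta$-Lipschitz maps $D\to D$ is
\emph{$S$-admissible} for $\vp\in\cg$ if:
\begin{enumerate}
\item $\vp\psi(D)\subset A$ and $f^N\vp\psi\in\cg$ for every $\psi\in\Psi$;
\item $d_N(\vp\psi(z),\vp\psi'(z'))>\rho$ for distinct $\psi,\psi'\in\Psi$ and all
$z,z'\in D$.
\end{enumerate}
We say that $S$ \emph{has rate $a$}, with \emph{margin} $\gamma>0$, if for every
$\vp\in\cg$ there is a set $\Psi$ with $|\Psi|\ge e^{aN}$ that is $S$-admissible
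for all $\vp'\in\cg$ with $\dist(\vp,\vp')<\gamma$.
\end{definition}

\begin{definition}\label{def_br}
The system has a \emph{branching structure of rate $a$} if one can choose
$D,\theta,\rho$, a thin set $\cg$ and an integer $n$ so that the constraint $(n,X)$
has rate $a$.
\end{definition}

\section{Invariant Sets with Entropy Estimates}\label{sec_inv}

This section is purely topological. Its goal is the following criterion.

\begin{proposition}\label{pr_lambda}
Suppose that $(X,f)$ is Lipschitz, is asymptotically entropy expansive, and has a
branching structure of rate $a_0$. Then for every $c\in(h(f)-a_0,a_0)$ there is a
compact invariant set $\Lambda$ with $h(\Lambda)=c$.
\end{proposition}

The data $D,\theta,\rho,\cg$ of the branching structure are fixed from now on.

\subsection{Construction}
The \emph{concatenation} of $S=(N,A)$ and $S'=(N',A')$ is
$$SS':=(N+N',A\cap f^{-N}(A')).$$

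\begin{lemma}\label{le_concat}
If $S,S'$ have rates $a,a'$ with margins $\gamma,\gamma'$, then $SS'$ has rate
$(aN+a'N')/(N+N')$ with margin $\min\{\gamma,L^{-N}\gamma'\}$.
\end{lemma}

\begin{proof}
Given $\vp\in\cg$, take the set $\Psi$ provided by $S$. For each $\psi\in\Psi$,
take the set $\Psi'_\psi$ provided by $S'$ for $f^N\vp\psi\in\cg$. Consider all
maps $\psi\psi'$ with $\psi\in\Psi$ and $\psi'\in\Psi'_\psi$.

Let $\vp'\in\cg$ be within the stated margin of $\vp$. Then $\Psi$ is
$S$-admissible for $\vp'$, and $f^N\vp'\psi\in\cg$ is within $\gamma'$ of
$f^N\vp\psi$. So $\Psi'_\psi$ is $S'$-admissible for $f^N\vp'\psi$, which gives
condition (1). Two sets $\vp'\psi\psi'(D)$ are separated during the time interval
$[0,N]$ if the maps $\psi$ differ, and during $[N,N+N']$ if only the maps $\psi'$
differ. This gives condition (2), and shows that the compositions are distinct.
\end{proof}

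In particular, $S^t=(tN,S[tN])$ has rate $a$ with margin $\gamma L^{-tN}$.

\subsection{Lower Estimate of Entropy}

\begin{lemma}\label{le_low}
If $S$ has rate $a$, then $K_S\ne\emptyset$ and $h(S)\ge a$.
\end{lemma}

\begin{proof}
Since $S^t$ has rate $a$, we have $\sss(S[tN],tN,\rho)\ge e^{atN}$. So the
decreasing compact sets $S[tN]$ are nonempty, and Lemma \ref{le_count} applies.
\end{proof}

\subsection{Upper Estimates of Entropy}
The next lemma lowers the rate and the entropy by the same amount. Its proof is a
random sampling argument of the kind used for $\ep$-nets \cite{HW}.

\begin{lemma}\label{le_thin}
Let $S=(N,A)$ have rate $a$, let $0<s<a$, and let $\ep>0$. Then some refinement
$S'$ of $S$ has rate $a-s-\ep$ and satisfies $h(S')\le h(S)-s+\ep$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a margin for $S$. Choose $\delta\in(0,\rho/2)$ with
$h^*(6\delta)<\ep/2$. By equicontinuity there is $t_0$ such that every $\vp\in\cg$
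maps sets of diameter at most $\theta^{t_0}\diam D$ to sets of diameter at most
$\delta L^{-N}$. Let $t$ be large, and put $M:=tN$ and $M':=M-t_0N$.

For $\vp\in\cg$, construct the compositions $\psi=\psi_1\cdots\psi_t$ for $S^t$ as
in Lemma \ref{le_concat}, keeping only one continuation of each initial string
$(\psi_1,\dots,\psi_{t-t_0})$. We obtain a set $\Psi(\vp)$ of at least $e^{aM'}$
maps, which is $S^t$-admissible for every $\vp'\in\cg$ within $\gamma L^{-M}$ of
$\vp$. The sets $\vp\psi(D)$, $\psi\in\Psi(\vp)$, are more than $\rho$ apart in the
metric $d_{M'}$. Each of them has $d_{M'}$-diameter at most $\delta$. Indeed, for
$i<t-t_0$ the map $f^{iN}\vp\psi$ is an element of $\cg$ composed with
$\psi_{i+1}\cdots\psi_t$, so its image has diameter at most $\delta L^{-N}$.

Let $Y$ be a maximal $\delta$-separated subset of $(S[M],d_M)$. By Lemma
\ref{le_count}, $|Y|\le e^{M(h(S)+\ep/4)}$ for large $t$. For $\psi\in\Psi(\vp)$,
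choose $y(\vp,\psi)\in Y$ within $d_M$-distance $\delta$ of some point of
$\vp\psi(D)$. For fixed $\vp$ these points are distinct, because $2\delta<\rho$.

Put $\gamma':=\frac12\min\{\gamma,\delta\}L^{-M}$. As $\cg$ is thin, for large $t$
it has a $\gamma'$-dense subset $\cN$ with $\ln|\cN|\le e^{(a-s)M/2}$. Form a
random set $R\subset Y$ by keeping each point independently with probability
$e^{-sM}$, and put
$$\Psi_R(\vp):=\{\psi\in\Psi(\vp):y(\vp,\psi)\in R\}.$$
By Chernoff's inequality, the probability that
$|\Psi_R(\vp)|<\frac12e^{aM'-sM}$ for some $\vp\in\cN$ is at most
$|\cN|\exp(-\frac18e^{aM'-sM})$. This tends to $0$ as $t\to\infty$. Together with
Markov's inequality, this allows us to fix $R$ such that
\begin{equation}\label{eq_R}
|R|\le3e^{-sM}|Y|,\qquad
|\Psi_R(\vp)|\ge\tfrac12e^{aM'-sM}\quad\text{for all }\vp\in\cN.
\end{equation}
Define $S':=(M,A')$, where
$$A':=\{x\in S[M]:d_{M'}(x,R)\le3\delta\}.$$

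Suppose that $\vp\in\cN$, $\vp'\in\cg$ and $\dist(\vp,\vp')<2\gamma'$. For
$\psi\in\Psi_R(\vp)$, the set $\vp'\psi(D)$ lies in $S[M]$ and within
$d_{M'}$-distance $3\delta$ of $y(\vp,\psi)$. So $\Psi_R(\vp)$ is $S'$-admissible
for $\vp'$. By \eqref{eq_R}, for large $t$ the constraint $S'$ has rate $a-s-\ep$
with margin $\gamma'$.

Finally, cover $X$ by $W_0$ sets of $d_{t_0N}$-diameter at most $6\delta$. The
number $W_0$ does not depend on $t$, and $A'$ is covered by $W_0|R|$ sets of
$d_M$-diameter at most $6\delta$. Lemma \ref{le_cover} and \eqref{eq_R} give
$h(S')\le h(S)-s+\ep$ for large $t$.
\end{proof}

\begin{lemma}\label{le_mix}
Let $S$ have rate $a$, and let $S''$ be a refinement of $S$ with rate $a''$. For
every rational $w\in(0,1)$ and every $\ep>0$, some refinement $S'$ of $S$ has rate
$wa+(1-w)a''$ and satisfies
$$h(S')\le wh(S)+(1-w)h(S'')+\ep.$$
\end{lemma}

\begin{proof}
Write $S''=(N'',A'')$. Take a large $M$ such that $wM$ and $(1-w)M$ are multiples
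of $N''$, and put
$$S':=\bigl(M,\ S[wM]\cap f^{-wM}(S''[(1-w)M])\bigr).$$
This refines $S$, and it has the stated rate by Lemma \ref{le_concat}. Choose
$\delta$ with $h^*(2\delta)<\ep/2$. The set defining $S'$ is covered by
$$\sss(S[wM],wM,\delta)\cdot\sss(S''[(1-w)M],(1-w)M,\delta)$$
sets of $d_M$-diameter at most $2\delta$. Now apply Lemmas \ref{le_count} and
\ref{le_cover}.
\end{proof}

\subsection{Proof of Proposition \ref{pr_lambda}}
Fix $c\in(h(f)-a_0,a_0)$. For a constraint $S$, put
$$\tau(S):=\sup\{b:\text{some refinement $S''$ of $S$ has rate $b$ and }h(S'')<c\},$$
with $\sup\emptyset=-\infty$. By Lemma \ref{le_low}, $\tau(S)\le c$. Also
$\tau(S')\le\tau(S)$ if $S'$ refines $S$. Call a pair $(S,a)$ \emph{suitable} if
$$S\text{ has rate }a,\qquad a>\tau(S),\qquad h(S)-a<c.$$
Since $S$ refines itself, a suitable pair satisfies $h(S)\ge c$. The constraint
$(n,X)$ of Definition \ref{def_br} forms a suitable pair with $a_0$.

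\begin{lemma}\label{le_step}
If $(S,a)$ is suitable and $\ep>0$, there is a suitable pair $(S',a')$ such that
$S'$ refines $S$ and $h(S')<c+\ep$.
\end{lemma}

\begin{proof}
Put $\Delta:=h(S)-a<c$. We may assume that $\Delta+\ep<c$. Lemma \ref{le_thin}
applies to every $s\in(h(S)-c,a)$, and yields refinements of entropy less than $c$
with rates arbitrarily close to $a-s$. Hence
$$\tau(S)\ge a-(h(S)-c)=c-\Delta.$$
Choose a rational $w\in(0,1)$ with $w(h(S)-c)<\ep/2$. Since $a>\tau(S)$, there is a
refinement $S''$ with $h(S'')<c$ whose rate $a''$ is so close to $\tau(S)$ that
$$a':=wa+(1-w)a''>\tau(S).$$
Lemma \ref{le_mix} gives a refinement $S'$ of $S$ with rate $a'$ and
$$h(S')\le wh(S)+(1-w)c+\ep/2<c+\ep.$$
Then $a'>\tau(S)\ge\tau(S')$, and $h(S')-a'<c+\ep-(c-\Delta)<c$.
\end{proof}

By induction we obtain decreasing compact invariant sets $\Lambda_j$ with
$c\le h(\Lambda_j)<c+1/j$. Put $\Lambda:=\bigcap_j\Lambda_j$, so that
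$h(\Lambda)\le c$. Each $\Lambda_j$ carries an invariant measure of entropy at
least $c$. Any limit point of these measures is carried by $\Lambda$, and has
entropy at least $c$ by upper semi-continuity. Thus $h(\Lambda)=c$. \qed

\section{Holomorphic Discs with Volume Estimates}\label{sec_disc}

In this section $(X,\omega)$ is a compact connected K\"ahler manifold of dimension
$k$, and $f$ is a surjective holomorphic self-map with $h(f)>0$. The distance $d$
comes from $\omega$, and $L\ge2$ is a Lipschitz constant for $f$. We prove the
following.

\begin{proposition}\label{pr_branch}
For every $a<h(f)$, the system $(X,f)$ has a branching structure of rate $a$.
\end{proposition}

Put $\lambda:=\max_q\lambda_q=e^{h(f)}$, and let $p$ be the least index with
$\lambda_p=\lambda$. As $\lambda_0=1$, we have $p\ge1$. Fix $\xi\in(1,\lambda)$
larger than every $\lambda_q$ with $q<p$, and larger than the modulus of every
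eigenvalue of $f^*$ on $H^{p,p}$ that has modulus less than $\lambda$. Put
$\kappa:=\xi/\lambda<1$.

We use the maximum norm on $\CC^q$, and write $P^q_s:=\{z\in\CC^q:|z|<s\}$ and
$P_s:=P^p_s$. The Euclidean K\"ahler form on $\CC^p$ is $\omega_0$. Fix $r_0>0$ and
$C_0\ge1$ such that every $y\in X$ has a $C_0$-bi-Lipschitz holomorphic chart
$\zeta_y:B(y,4r_0)\to\CC^k$ with $\zeta_y(y)=0$. Let $\cd$ be the set of holomorphic
maps $\vp:P_4\to X$ with $\diam\vp(P_4)\le r_0$. By Cauchy's estimates, the
derivatives of these maps are uniformly bounded on $P_s$ for each $s<4$. Define
$$V_n(\vp,s):=\lambda^{-n}\int_{P_s}(f^n\vp)^*\omega^p\qquad(\vp\in\cd,\ s<4).$$
Constants denoted by $C$, or implied by $\lesssim$, may depend on the data above
and on fixed radii and cut-off functions. They never depend on $\vp$ or on the
times.

\subsection{Volume Estimates}
We adapt to discs the $dd^c$-method of Dinh and Sibony \cite{DS1} and the volume
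argument of Gromov \cite{Gr}. A real $(q,q)$-form is called nonnegative if it is
nonnegative on every complex $q$-plane. This property is preserved by holomorphic
pull-backs and by products with nonnegative $(1,1)$-forms.

For a tuple $J=(j_1\le\dots\le j_q)$ of nonnegative integers, put
$$\omega_J:=(f^{j_1})^*\omega\wedge\dots\wedge(f^{j_q})^*\omega,\qquad|J|:=j_q,$$
with $\omega_\emptyset=1$ and $|\emptyset|=0$. For a smooth real $(q,q)$-form $U$,
define the seminorm
$$[U]:=\inf\Bigl\{\sum_Jc_J\xi^{|J|}:\ c_J\ge0,\ \sum_Jc_J\omega_J\pm U\ge0\Bigr\},$$
where the sums are finite and run over tuples of length $q$. Then
\begin{equation}\label{eq_semi}
[U]\lesssim\|U\|_\infty,\qquad[f^*U]\le\xi[U],\qquad[\omega\wedge U]\le[U].
\end{equation}
Let $\cH^q$ be the finite-dimensional space of harmonic real $(q,q)$-forms, with
the sup norm. It contains $\omega^q$, and $\omega\wedge\cH^{q-1}\subset\cH^q$. For
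$q\ge1$, the $dd^c$-lemma gives
\begin{equation}\label{eq_TB}
f^*H=TH+dd^c(BH)\qquad(H\in\cH^q).
\end{equation}
Here $T:\cH^q\to\cH^q$ represents $f^*$ on $H^{q,q}(X,\RR)$, and $B$ is a linear map
into the smooth real $(q-1,q-1)$-forms.

\begin{lemma}\label{le_dec}
Let $J=(j_1\le\dots\le j_q)$, where $1\le q\le p$.
\begin{enumerate}
\item $\omega_J=(f^{j_1})^*H+dd^cU$, where $H\in\cH^q$,
$\|H\|\lesssim\xi^{|J|-j_1}$ and $[U]\lesssim\xi^{|J|}$.
\item If $q<p$, then $\omega_J=H'+dd^cU'$, where $H'\in\cH^q$ and
$\|H'\|+[U']\lesssim\xi^{|J|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $q$. For $q=1$, (1) holds with $H=\omega$ and $U=0$. For $q>1$,
write $\omega_J=(f^{j_1})^*(\omega\wedge\omega_{J'})$, where
$J'=(j_2-j_1,\dots,j_q-j_1)$. Then (2) for $J'$ and \eqref{eq_semi} give (1) for $J$.

It remains to deduce (2) from (1) when $q<p$. Iterating \eqref{eq_TB}, we get
$$(f^j)^*H=T^jH+dd^c\sum_{i=0}^{j-1}(f^i)^*BT^{j-1-i}H.$$
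We have $\|T^j\|\lesssim\xi_0^j$ for some $\xi_0<\xi$. By \eqref{eq_semi}, the
seminorm of the last sum is
$\lesssim\sum_i\xi^i\xi_0^{j-1-i}\|H\|\lesssim\xi^j\|H\|$. Take $j=j_1$.
\end{proof}

\begin{lemma}\label{le_mass}
Let $0\le q<p$, $s<4$, and let $\chi\in C_c^\infty(P_4)$ be real. For all
$\vp\in\cd$, all tuples $J$ of length $q$ and all smooth real $(q,q)$-forms $U$,
\begin{align}
\int_{P_s}\vp^*\omega_J\wedge\omega_0^{p-q}&\lesssim\xi^{|J|},\label{eq_m1}\\
\Bigl|\int\chi\,\vp^*(dd^cU)\wedge\omega_0^{p-q-1}\Bigr|&\lesssim[U].\label{eq_m2}
\end{align}
\end{lemma}

\begin{proof}
For $q=0$, \eqref{eq_m1} is trivial. Assume \eqref{eq_m1} for some $q$ and all
$s<4$. By Stokes' theorem, the integral in \eqref{eq_m2} equals
$\int dd^c\chi\wedge\vp^*U\wedge\omega_0^{p-q-1}$. Let $W=\sum c_J\omega_J$ satisfy
$W\pm U\ge0$. As $C\omega_0\pm dd^c\chi\ge0$, the integrand is bounded in absolute
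value by $C\vp^*W\wedge\omega_0^{p-q}$. This proves \eqref{eq_m2} for $q$.

If $q+1<p$, then \eqref{eq_m1} for $q+1$ follows from \eqref{eq_m2} for $q$ and
Lemma \ref{le_dec}(2), applied with a cut-off $\chi\ge0$ equal to $1$ on $P_s$.
\end{proof}

The next lemma says that the normalized volumes of a disc at two large times are
comparable, and that they bound the number of orbits starting in the disc.

\begin{lemma}\label{le_vol}
Let $0<s<s'<4$. For all $\vp\in\cd$, $m,n\ge0$ and $0<r\le r_0$,
\begin{align}
V_n(\vp,s)&\le C(m+n+1)^C\bigl(V_m(\vp,s')+\kappa^{\min\{m,n\}}\bigr),\label{eq_v1}\\
V_n(\vp,s)&\le C(n+1)^C,\label{eq_v2}\\
\sss(\vp(P_s),n,r)&\le C(n+1)^Cr^{-2p}\lambda^n\bigl(V_n(\vp,s')+\kappa^n\bigr).
\label{eq_v3}
\end{align}
\end{lemma}

\begin{proof}
Fix $s''\in(s,s')$ and $\chi\in C_c^\infty(P_{s'})$ with $0\le\chi\le1$ and $\chi=1$
on $P_{s''}$. Define linear functionals $u_n$ on $\cH^p$ and numbers $\alpha_n$ by
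$$u_n(H):=\int\chi\,(f^n\vp)^*H,\qquad\alpha_n:=\lambda^{-n}u_n(\omega^p).$$
Since $C\|H\|\omega^p\pm H\ge0$, the norm $\|u_n\|$ is comparable to
$\lambda^n\alpha_n$. Also $\|u_0\|\lesssim1$. By \eqref{eq_TB}, \eqref{eq_m2} and
\eqref{eq_semi},
$$u_{n+1}=T^tu_n+e_n,\qquad\|e_n\|\lesssim\xi^n,$$
where $T^t$ is the transpose of $T$.

Write $u_n=u_n'+u_n''$, where $u_n'$ is the component in the generalized eigenspaces
of $T^t$ for eigenvalues of modulus $\lambda$, and $u''_n$ is the component in the
others. The other eigenvalues have modulus less than $\xi$, so
$\|u_n''\|\lesssim\xi^n$. On the first subspace we have
$\|(T^t)^j\|\lesssim(|j|+1)^C\lambda^j$ for all integers $j$, positive or negative.
Solving the recurrence forwards or backwards from time $m$ gives
$$\lambda^{-n}\|u_n'\|\lesssim(m+n+1)^C
\Bigl(\lambda^{-m}\|u_m'\|+\sum_{j\ge\min\{m,n\}}\kappa^j\Bigr).$$
Consequently
\begin{equation}\label{eq_alpha}
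\alpha_n\lesssim(m+n+1)^C\bigl(\alpha_m+\kappa^{\min\{m,n\}}\bigr).
\end{equation}
This implies \eqref{eq_v1}. The case $m=0$ gives \eqref{eq_v2}.

Put $\Omega:=\omega_0+\sum_{j=0}^n(f^j\vp)^*\omega$. Then $\Omega^p$ is a sum of
$(n+2)^p$ terms $\vp^*\omega_J\wedge\omega_0^{p-q}$ with $|J|\le n$. For $q<p$, the
integral of such a term against $\chi$ is $\lesssim\xi^n$ by \eqref{eq_m1}. For
$q=p$, Lemma \ref{le_dec}(1), \eqref{eq_m2} and \eqref{eq_alpha} give
$$\int\chi\,\vp^*\omega_J\lesssim\xi^{n-j_1}\lambda^{j_1}\alpha_{j_1}+\xi^n
\lesssim(n+1)^C(\lambda^n\alpha_n+\xi^n).$$
Therefore
\begin{equation}\label{eq_graph}
\int_{P_{s''}}\Omega^p\lesssim(n+1)^C\lambda^n\bigl(V_n(\vp,s')+\kappa^n\bigr).
\end{equation}

Let $z_i\in P_s$ be points whose images under $\vp$ are pairwise at $d_n$-distance
greater than $r$. The open sets
$O_i:=\{z\in P_{s''}:d_n(\vp(z),\vp(z_i))<r/2\}$ are disjoint. Embed $O_i$ in
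$\CC^{p+k(n+1)}$ by
$$z\mapsto\Bigl(z-z_i,\ \bigl(\zeta_{f^j\vp(z_i)}f^j\vp(z)\bigr)_{0\le j\le n}\Bigr).$$
For a small constant $c_0>0$ independent of $n$, the image meets the Euclidean ball
of radius $c_0r$ about the origin in a closed $p$-dimensional complex submanifold
containing the origin. By Lelong's inequality, its volume is at least that of a ball
of radius $c_0r$ in $\CC^p$, whatever the ambient dimension. Hence
$r^{2p}\lesssim\int_{O_i}\Omega^p$. Summing over $i$ and using \eqref{eq_graph}
proves \eqref{eq_v3}.
\end{proof}

\begin{lemma}\label{le_exist}
We have $\inf_{n\ge0}\sup_{\vp\in\cd}V_n(\vp,1)>0$.
\end{lemma}

\begin{proof}
Put $I_n:=\int_X(f^n)^*\omega^p\wedge\omega^{k-p}$. For $H\in\cH^p$ and
$H'\in\cH^{k-p}$ we have $|\int_X(f^n)^*H\wedge H'|\lesssim\|H\|\|H'\|I_n$. By
duality, $\lambda^n\le\|T^n\|\lesssim I_n$.

Cover $X$ by finitely many sets $\Phi_i(P^k_1)$, where each $\Phi_i:P^k_4\to X$ is a
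holomorphic embedding whose image has diameter at most $r_0$. On $P_1^k$, bound
$\Phi_i^*\omega$ by a multiple of the Euclidean form. By Fubini's theorem, the
restriction $\vp$ of some $\Phi_i$ to some $p$-dimensional slice parallel to a
coordinate subspace satisfies $I_n\lesssim\lambda^nV_n(\vp,1)$.
\end{proof}

\subsection{Reparametrizations}
We need a version of Yomdin's reparametrization theorem \cite{Yo} in which the
charts are holomorphic. We pay for this by discarding a set of very small measure.
Lemma \ref{le_hyp} belongs to the theory of doubling coverings and complex cells;
see \cite{FY,CFY} and especially \cite{BN}, whose fiberwise approach we follow. We
give a direct proof of the weak form that we need. In Lemmas
\ref{le_har}--\ref{le_one}, constants depend only on the dimension of the polydisc.

For $0<\eta\le1/8$, the \emph{$\eta$-subdivision} of a map $\psi$ defined on $P^q_4$
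consists of the maps $z\mapsto\psi(z_0+\eta z)$ on $P_4^q$. Here $z_0$ ranges over
$O(\eta^{-2q})$ points of $P^q_1$ such that the sets $z_0+\eta P^q_1$ cover $P^q_1$.
Each set $z_0+\eta P^q_4$ lies in $P^q_{3/2}$ and has diameter at most $8\eta$.

\begin{lemma}\label{le_har}
Let $0<\delta\le1\le G$, and let $g$ be a holomorphic function on $P^q_2$ with
$0<|g|\le G$. If $z,z'\in P^q_{3/2}$ and $|z-z'|\le(C\ln(eG/\delta))^{-1}$, then
$$|g(z')-g(z)|\le\tfrac1{100}\max\{|g(z)|,\delta\}.$$
\end{lemma}

\begin{proof}
Apply Harnack's inequality to the positive pluriharmonic function $\ln(eG/|g|)$. On
$P^q_{3/2}$ it gives
$$|\nabla g|\lesssim|g|\ln(eG/|g|)\le\max\{|g|,\delta\}\ln(eG/\delta).$$
Gronwall's inequality on the segment $[z,z']$ completes the proof.
\end{proof}

\begin{lemma}\label{le_hyp}
Let $Q\not\equiv0$ be a polynomial on $\CC^q$, let $0<\delta<1$, and put
$\ell:=2+\deg Q+\ln(1/\delta)$. There are at most $\ell^C$ holomorphic maps
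$\psi:P^q_4\to P^q_2\setminus\{Q=0\}$ such that the sets $\psi(P^q_1)$ cover $P^q_1$
except for a set of Lebesgue measure at most $\delta$.
\end{lemma}

\begin{proof}
We use induction on $q$, the case $q=0$ being trivial. We may assume that $Q$ is
square-free. Write points as $(x,y)\in\CC^{q-1}\times\CC$. Choose $v_1\in[0,1]$ and
$v_2\in[2,3]$ with $Q(\cdot,v_i)\not\equiv0$. Let $R(x)$ be the product of
$Q(x,v_1)$, $Q(x,v_2)$, the leading coefficient of $Q$ in $y$, and the discriminant
of $Q$ in $y$. The last factor is taken to be $1$ if $\deg_yQ\le1$. Then
$R\not\equiv0$ and $\deg R\lesssim\ell^2$. Apply the inductive hypothesis to $R$ and
$\delta/10$.

On each of the resulting maps, the roots of $Q$ in $y$ are holomorphic functions
$y_i$ on $P^{q-1}_4$. They are distinct at every point, and they omit $v_1$ and
$v_2$. Ignore the roots with $|y_i|>3$ throughout $P^{q-1}_2$, since they cannot meet
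a map into $P_2^q$. By Schottky's theorem, the remaining roots are bounded on
$P^{q-1}_2$ by an absolute constant.

Put $\delta_1:=\delta/(C\ell)$, with $C$ so large that the points $(x,y)\in P^q_1$
for which $Q(x,\cdot)$ has a root within $\delta_1$ of $y$ have measure at most
$\delta/2$. Pass to the $\eta$-subdivisions with $\eta=1/(C'\ell)$, where $C'$ is
large. Let $u\mapsto x(u)$ be one of the new maps, and keep the notation $y_i(u)$
for its roots. By Cauchy's estimates and Lemma \ref{le_har}, for all
$u,u_0\in P^{q-1}_4$,
\begin{equation}\label{eq_roots}
\begin{gathered}
|y_i(u)-y_i(u_0)|\le\tfrac1{100},\\
|(y_i-y_j)(u)-(y_i-y_j)(u_0)|\le\tfrac1{100}\max\{|(y_i-y_j)(u_0)|,\delta_1\}.
\end{gathered}
\end{equation}
Consider the following maps on $P^{q-1}_4\times P^1_4$:
\begin{align*}
\text{(a)}\quad&(u,t)\mapsto\bigl(x(u),\ t_0+t/100\bigr),\\
\text{(b)}\quad&(u,t)\mapsto\bigl(x(u),\ y_i(u)+\sigma(t_0+t/100)\bigr).
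\end{align*}
Here $t_0$ ranges over a fixed finite subset of $P^1_2$ that is within distance less
than $1/100$ of every point of $P^1_2$, and $\sigma$ ranges over the powers of $2$
in $[\delta_1/2,1/10]$. Keep those maps whose image lies in
$P_2^q\setminus\{Q=0\}$. In total there are at most $\ell^C$ of them.

Let $(x,y)\in P^q_1$, where $x=x(u_0)$ and $u_0\in P^{q-1}_1$. Put
$\varrho:=\min_i|y-y_i(u_0)|$, with $\varrho=\infty$ if there is no root. It suffices
to show that $(x,y)$ is covered when $\varrho\ge\delta_1$, since the other points of
$P_1^q$ have measure at most $\pi\delta/10+\delta/2<\delta$.

If $\varrho>1/10$, take (a) with $|t_0-y|<1/100$. Its last coordinate stays within
$1/20$ of $y$, so it is kept by \eqref{eq_roots}. It covers $(x,y)$.

If $\varrho\le1/10$, take (b), where $y_i(u_0)$ is a root nearest to $y$,
$\sigma\le\varrho<2\sigma$, and $|t_0-(y-y_i(u_0))/\sigma|<1/100$. This map covers
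$(x,y)$, and its last coordinate $y'$ satisfies $|y'|<2$. For every $j$ we have
$|(y_i-y_j)(u_0)|\le2|y-y_j(u_0)|$. So \eqref{eq_roots} gives
$$|(y'-y_j(u))-(y-y_j(u_0))|\le\frac\sigma{20}+\frac{|y-y_j(u_0)|}{50}<|y-y_j(u_0)|.$$
Thus $y'\ne y_j(u)$, and the map is kept.
\end{proof}

\begin{lemma}\label{le_one}
Let $F:P_4\to\CC^m$ be holomorphic with $|F|\le G$, where $G\ge1$. Let $0<\delta<1$,
and put $\ell:=2+m+\ln(G/\delta)$. There are at most $\ell^C$ holomorphic maps
$\psi:P_4\to P_2$ with $|F\psi|\le4$ such that the sets $\psi(P_1)$ cover
$\{z\in P_1:|F(z)|\le1\}$ except for a set of measure at most $\delta$.
\end{lemma}

\begin{proof}
Truncating the Taylor series, we find nonzero polynomials $Q_i$ of degree $O(\ell)$
with $|F_i-Q_i|\le1$ on $P_2$. Apply Lemma \ref{le_hyp} to $Q_1\cdots Q_m$. Each
resulting map $\psi$ satisfies $0<|Q_i\psi|\le G+1$. Pass to the $\eta$-subdivisions
with $\eta=1/(C\ell)$, and keep the new maps whose image contains a point where
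$|F|\le1$. At that point $|Q_i|\le2$. By Lemma \ref{le_har}, $|Q_i|\le3$ on the whole
image, and hence $|F|\le4$ there.
\end{proof}

\begin{lemma}\label{le_rep}
Put $C_1:=4C_0^2$. Let $n$ be sufficiently large, put $b:=\lceil\sqrt n\,\rceil$, and
let $e^{-n}\le r\le r_0L^{-b}/C_1$. For all $\vp\in\cd$ and $y\in X$, there are at
most $\exp(n^{2/3})$ holomorphic maps $\psi:P_4\to P_{7/2}$ such that:
\begin{enumerate}
\item $d_n(\vp\psi(z),y)\le C_1r$ for all $z\in P_4$;
\item the sets $\psi(P_1)$ cover $Z:=\{z\in P_3:d_n(\vp(z),y)\le r\}$ except for a
set of measure at most $e^{-n^2/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Z\ne\emptyset$, so that $\vp(P_4)\subset B(y,4r_0)$. Start with a
bounded number of maps $z\mapsto z_0+z/8$, $z_0\in P_3$, whose images of $P_1$ cover
$P_3$. For a map $\psi$ and $0\le j\le n$, put
$$F_j:=(C_0r)^{-1}\,\zeta_{f^j(y)}f^j\vp\psi$$
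where this is defined. We have $|F_j|\le1$ on $\psi^{-1}(Z)$. Moreover,
$|F_j(z)|\le4$ implies $d(f^j\vp\psi(z),f^j(y))\le C_1r$.

Apply Lemma \ref{le_one} to $F_0$ with $\delta=e^{-n^2}$, and replace $\psi$ by its
compositions with the resulting maps. Now suppose that $i<n$ and that a current map
$\psi$ satisfies $d_i(\vp\psi(z),y)\le C_1r$ on $P_4$. Put $i':=\min\{i+b,n\}$. Since
$C_1rL^b\le r_0$, the map $(F_{i+1},\dots,F_{i'})$ is defined on all of $P_4$. Apply
Lemma \ref{le_one} to it with the same $\delta$, and compose again. The new maps
satisfy $d_{i'}(\vp\psi(z),y)\le C_1r$ on $P_4$.

In each application we may take $G=e^{2n}$, so the number of maps is multiplied by at
most $n^C$. There are at most $\sqrt n+2$ steps, which gives the bound on the number
of maps. All current maps send $P_4$ into $P_4$, so their Jacobians on $P_1$ are
uniformly bounded. Each step therefore discards from $Z$ a set of measure at most
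$C\exp(n^{2/3}-n^2)$, and (2) follows.
\end{proof}

\subsection{Proof of Proposition \ref{pr_branch}}
Fix $\eta>0$ such that $e^{-\eta}>\kappa$ and $a<\ln\lambda-2\eta$. Let $n$ be large,
and put
$$\rho:=\exp(-n^{2/3}),\qquad\cg:=\{\vp\in\cd:V_n(\vp,1)\ge e^{-\eta n}\}.$$
By Lemma \ref{le_exist}, $\cg\ne\emptyset$. Let $D$ be the closure of $P_{7/2}$,
equipped with the Kobayashi distance of $P_4$. We identify each $\vp\in\cg$ with its
restriction to $D$. By the Schwarz lemma, every holomorphic map $P_4\to P_{7/2}$
restricts to a $\theta$-Lipschitz self-map of $D$, where $\theta=7/8$.

The set $\cg$ is thin. Indeed, each of its elements takes values in one of finitely
many charts. It is then determined on $D$, up to an error $e^{-t}$, by $O(t^p)$ Taylor
coefficients known to precision $e^{-Ct}$. So $\exp(O(t^{p+1}))$ balls suffice.

In the next proof, $o(n)$ denotes quantities that are uniform in $\vp$.

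\begin{lemma}\label{le_children}
If $n$ is sufficiently large, then for every $\vp\in\cg$ there is a set $\Psi$ of at
least $e^{an}$ holomorphic maps $P_4\to P_{7/2}$ such that:
\begin{enumerate}
\item $\diam f^n\vp\psi(P_4)\le r_0/2$ and $V_n(f^n\vp\psi,1)\ge2e^{-\eta n}$ for every
$\psi\in\Psi$;
\item $d_n(\vp\psi(z),\vp\psi'(z'))>2\rho$ for distinct $\psi,\psi'\in\Psi$ and all
$z,z'\in P_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq_v2},
$$e^{-\eta n}\le V_n(\vp,1)\le V_n(\vp,2)\le V_n(\vp,3)\le e^{o(n)}.$$
So there is $i\in\{1,2\}$ such that $v:=V_n(\vp,i)$ satisfies
\begin{equation}\label{eq_double}
V_n(\vp,i+1)\le v\,e^{\eta n/2+o(n)}.
\end{equation}
Note that $\kappa^n/v$ is exponentially small, and that $\lambda^nv\ge1$. Put
$s:=i+\frac12$. For a Borel set $E\subset P_4$, put
$$\vol(E):=\int_E(f^{2n}\vp)^*\omega^p.$$
By \eqref{eq_v1}, applied to the radii $i<s$ and with $m=2n$,
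\begin{equation}\label{eq_total}
\vol(P_s)\ge\lambda^{2n}v\,e^{-o(n)}.
\end{equation}

Take a maximal $\rho$-separated subset of $(\vp(P_s),d_n)$. Apply Lemma \ref{le_rep}
with $r=\rho$ at each of its points, and let $\Psi_0$ be the set of all resulting maps.
By \eqref{eq_v3}, applied to the radii $s<i+1$, and by \eqref{eq_double},
\begin{equation}\label{eq_number}
|\Psi_0|\le\lambda^nv\,e^{\eta n/2+o(n)}.
\end{equation}
The part of $P_s$ not covered by the sets $\psi(P_1)$, $\psi\in\Psi_0$, has Lebesgue
measure at most $e^{O(n)-n^2/2}$. The density of $\vol$ on $P_3$ is at most
$CL^{4pn}$, so this part contributes at most $1$ to $\vol$.

For $\psi\in\Psi_0$, the set $\vp\psi(P_4)$ has $d_n$-diameter at most
$2C_1\rho\le r_0/2$. In particular, $f^n\vp\psi\in\cd$. By the area formula and
\eqref{eq_v2},
\begin{equation}\label{eq_each}
\vol(\psi(P_1))\le\lambda^nV_n(f^n\vp\psi,1)\le\lambda^ne^{o(n)}.
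\end{equation}
Call $\psi\in\Psi_0$ \emph{good} if $V_n(f^n\vp\psi,1)\ge2e^{-\eta n}$. By
\eqref{eq_number} and \eqref{eq_each}, the other maps together cover a volume of at
most $\lambda^{2n}v\,e^{-\eta n/2+o(n)}$. Let $E$ be the part of $P_s$ covered by the
sets $\psi(P_1)$ with $\psi$ good. Comparing with \eqref{eq_total}, we obtain
$$\vol(E)\ge\lambda^{2n}v\,e^{-o(n)}.$$

Let $\Psi$ be a maximal set of good maps satisfying (2), and put $r':=(4C_1+2)\rho$.
By maximality, $E$ is contained in the union of the sets
$$Z_\psi:=\{z\in P_3:d_n(\vp(z),\vp\psi(0))\le r'\},\qquad\psi\in\Psi.$$
Apply Lemma \ref{le_rep} with $r=r'$ to $Z_\psi$. The estimate \eqref{eq_each} holds
for the resulting maps for the same reason as before, and the discarded set again
contributes at most $1$. Hence $\vol(Z_\psi)\le\lambda^ne^{o(n)}$. It follows that
$$|\Psi|\ge\lambda^nv\,e^{-o(n)}\ge\lambda^ne^{-2\eta n}\ge e^{an}.\qedhere$$
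\end{proof}

Fix $n$ as in Lemma \ref{le_children}. It remains to find a margin. Let
$\vp,\vp'\in\cg$ satisfy $\dist(\vp,\vp')<\gamma$, and let $\Psi$ be the set given for
$\vp$. Since $\psi(P_4)\subset D$, we have
$$d_n(\vp\psi(z),\vp'\psi(z))\le L^n\gamma\qquad(\psi\in\Psi,\ z\in P_4).$$
If $2L^n\gamma<\min\{\rho,r_0/2\}$, then the sets $\vp'\psi(D)$ are more than $\rho$
apart in $d_n$, and $f^n\vp'\psi\in\cd$. By Cauchy's estimates, $V_n(\cdot,1)$ is
uniformly continuous on $\cd$ for the uniform distance on $P_4$. So for a smaller
$\gamma$, independent of $\vp$, we also have $V_n(f^n\vp'\psi,1)\ge e^{-\eta n}$. Then
$\Psi$ is $(n,X)$-admissible for $\vp'$. Thus the constraint $(n,X)$ has rate $a$. \qed

\section{Proof of the Main Results}

\subsection{Proof of Theorem \ref{thmain}}
We may assume that $h(f)>0$. The map $f$ is $C^\infty$, hence Lipschitz and
asymptotically entropy expansive. For $c=h(f)$, take $\Lambda=X$. For $0<c<h(f)$, choose
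$a_0$ with
$$\max\{c,h(f)-c\}<a_0<h(f).$$
By Proposition \ref{pr_branch}, the system has a branching structure of rate $a_0$. By
Proposition \ref{pr_lambda}, there is a compact invariant set $\Lambda$ with
$h(\Lambda)=c$. In both cases, upper semi-continuity of the entropy gives an ergodic
measure on $\Lambda$ of entropy $c$. \qed

\subsection{Proof of the corollaries}
If $h(f)>0$, Theorem \ref{thmain} gives a nonempty compact invariant set of entropy
$h(f)/2$, which cannot be $X$. It also gives ergodic measures with different entropies.
This proves Corollary \ref{co_min}.

For Corollary \ref{co_zero}, it suffices to find a periodic point. Suppose that there is
none. The topological and holomorphic Lefschetz formulas \cite{AB} give
$$\sum_j(-1)^j\operatorname{tr}\bigl((f^*)^n|_{E_j}\bigr)=0\qquad\text{for all }n\ge1,$$
both for $E_j=H^j(X,\CC)$ and for $E_j=H^j(X,\mathcal O_X)$. Since $f$ has nonzero degree,
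$f^*$ is invertible on these spaces. By the Cayley--Hamilton theorem, the identity then
holds for $n=0$ as well. So the Euler characteristic and $\chi(X,\mathcal O_X)$ both
vanish, contrary to the hypothesis. Finally, $\chi(X,\mathcal O_X)$ equals $1$ for a
rationally connected projective manifold, and $m+1$ for an irreducible hyperk\"ahler
manifold of dimension $2m$. \qed

\end{document}
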